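\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dav}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{The Harris Bound $\alpha\le 0$ for Ising Models on\\ Inhomogeneous Random Graphs and Diluted Lattices}
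\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A prediction that goes back to Harris (1974) says that quenched disorder prevents the specific heat of a ferromagnet from diverging as a power: its critical exponent satisfies $\alpha\le0$. We prove this for the Ising model, without any scaling hypothesis. On any inhomogeneous random graph with $N$ vertices, bounded expected degrees and edge probabilities bounded away from one, the mean specific heat is at most $\exp(C\sqrt{\log N})$ at every temperature, critical or not. The mean energy per vertex is H\"older continuous in the temperature with every exponent below one, uniformly in $N$. In particular, $\alpha\le0$ on both sides of the transition for the bond-diluted and random-bond Ising models on $\Z^d$, in every dimension and at every positive strength of disorder. The same holds for site dilution. We also show that the sample-to-sample variance of any spin observable is at most $N^{o(1)}$ times its mean thermal variance, and that the increments of the log-partition function fluctuate by at most $N^{1/2+o(1)}|\beta-\beta'|$. The proof compares the model at a sequence of magnetic fields, using a fresh layer of the disorder at each step.
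\end{abstract}

\section{Introduction}

The Ising model on a random graph is the standard description of a ferromagnet with frozen impurities. Let $A$ be a symmetric $N\times N$ matrix with nonnegative entries and zero diagonal. At inverse temperature $\beta>0$, the model gives $\sigma\in\{-1,1\}^N$ a probability proportional to $e^{\beta H(\sigma)}$, and we write
\begin{equation}\label{eq:model}
H(\sigma):=\sum_{i<j}A_{ij}\sigma_i\sigma_j,\qquad
\cZ_N(\beta):=2^{-N}\sum_{\sigma}e^{\beta H(\sigma)},\qquad
f_N(\beta):=\frac1N\,\E\log\cZ_N(\beta).
\end{equation}
Here and below, $\E$ and $\Var$ refer to the randomness of the interactions. The first two derivatives of $\log\cZ_N$ are the thermal mean and variance of $H$. Thus $-f_N'$ is the mean energy per vertex and $\beta^2f_N''$ is the mean specific heat.

Much is known about $\log\cZ_N$ when the graph has no spatial structure. Its high-temperature fluctuations on Erd\H{o}s--R\'enyi graphs of diverging degree were found by Kabluchko, L\"owe and Schubert \cite{KLS}, and extended to graphon models in \cite{MBCB}. Bhowal and Mukherjee \cite{BM}, whose paper is our starting point, showed that for dense graphon models without self-loops the fluctuations have order $1/N$. Their limiting variance is built from a resolvent that becomes singular at the critical temperature. For Erd\H{o}s--R\'enyi graphs of bounded average degree, see \cite{CKRZZ} away from criticality and \cite{PS} at criticality. All these works use mean-field or tree-like structure. They leave open a basic question: what does the randomness of a general graph do to the log-partition function at a critical point?

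The expected answer goes back to A.\,B.~Harris \cite{Har74}. Suppose that the specific heat behaves like $|\beta-\beta_c|^{-\alpha}$. If $\alpha>0$ without disorder, then arbitrarily weak disorder should change the critical behavior, and the disordered system should have $\alpha\le0$. The main example is $\Z^3$, where numerical work gives $\alpha\approx0.110$ for the pure model \cite{KPSV} and $\alpha=-0.049(6)$ for diluted models \cite{HPPV}. The closest rigorous result is due to Chayes, Chayes, Fisher and Spencer \cite{CCFS86,CCFS89}, who proved the bound $\nu\ge2/d$ for the correlation length exponent. This gives $\alpha\le0$ only through the hyperscaling relation $2-\alpha=d\nu$, which is unproved for these models and is expected to fail for $d>4$. Their change-of-measure argument, applied directly to the energy, gives $f_N''=O(\sqrt N)$.

We prove the bound on $\alpha$ itself. It holds for random graphs of arbitrary geometry.

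\begin{defn}
Let $\kappa,D>0$. The random matrix $A$ is \emph{$(\kappa,D)$-admissible} if the entries $(A_{ij})_{i<j}$ are independent, take values in $[0,1]$, and satisfy
\[
\Var A_{ij}\ge\kappa\,\E A_{ij}^2\quad\text{for all }i<j,
\qquad
\sum_j\P(A_{ij}\ne0)\le D\quad\text{for all }i.
\]
\end{defn}

The adjacency matrix of a random graph with independent edges is admissible if the edge probabilities are at most $1-\kappa$ and the expected degrees are at most $D$. Examples are sparse graphon models with a bounded kernel \cite{BJR} and bond percolation on any graph of bounded degree. Throughout, we write
\[
\Lambda(n):=\exp\bigl(C\sqrt{\log(2+n)}\bigr),
\]
where $C$ is a constant. This function grows more slowly than every power of $n$.

\begin{theorem}\label{thm:main}
Let $A$ be $(\kappa,D)$-admissible and let $B>1$. There is $C=C(\kappa,D,B)$ such that, for all $N$ and all distinct $\beta,\beta'\in[1/B,B]$:
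\begin{enumerate}
\item[(i)] $f_N''(\beta)\le\Lambda(N)$;
\item[(ii)] $|f_N'(\beta)-f_N'(\beta')|\le|\beta-\beta'|\,\Lambda(1/|\beta-\beta'|)$;
\item[(iii)] $\Var\bigl(\log\cZ_N(\beta)-\log\cZ_N(\beta')\bigr)\le N\Lambda(N)\,|\beta-\beta'|^2$.
\end{enumerate}
\end{theorem}

Now let the vertices form a cube of $N$ sites in $\Z^d$, with $A_{xy}=0$ unless $x$ and $y$ are neighbors. In the \emph{random-bond model}, the nearest-neighbor entries are i.i.d.\ with any nonconstant law on $[0,1]$; this includes bond dilution. In the \emph{site-diluted model}, $A_{xy}=\upsilon_x\upsilon_y$ for neighbors, where the $\upsilon_x$ are i.i.d.\ Bernoulli$(p)$ and $0<p<1$. In both cases the quenched free energy $f:=\lim_Nf_N$ exists.

\begin{corollary}\label{cor:lattice}
For both models and every $d\ge2$, the function $f$ is continuously differentiable on $(0,\infty)$. For $B>1$ and distinct $\beta,\beta'\in[1/B,B]$,
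\[
f_N''(\beta)\le\Lambda(N)
\qquad\text{and}\qquad
|f'(\beta)-f'(\beta')|\le|\beta-\beta'|\,\Lambda(1/|\beta-\beta'|),
\]
where $C$ depends on $d$, $B$ and the law of the disorder. In particular, if $f''(\beta)\ge c|\beta-\beta_c|^{-\alpha}$ with $c>0$ almost everywhere in a one-sided neighborhood of some $\beta_c>0$, then $\alpha\le0$.
\end{corollary}

Hence, if the pure model on $\Z^3$ has $\alpha>0$, every amount of dilution changes this exponent. Both results come from an inequality that holds on every finite graph. We write $\sigma_e=\sigma_x\sigma_y$ for an edge $e=xy$, $\av{\cdot}$ for the Gibbs average with weights $\exp(\sum_eJ_e\sigma_e)$, and $\av{X;Y}:=\av{XY}-\av X\av Y$.

\begin{theorem}\label{thm:general}
Let $(J_e)$ be independent nonnegative couplings on a finite graph. Let $E_0$ be a set of $m$ edges such that $J_e\le B$ and $v_e:=\Var J_e>0$ for $e\in E_0$. The following hold with $C$ depending only on $B$.
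\begin{enumerate}
\item[(i)] For all real numbers $(a_e)_{e\in E_0}$,
\[
\sum_{e,f\in E_0}a_ea_f\,\E\av{\sigma_e;\sigma_f}\le\Lambda(m)\sum_{e\in E_0}\frac{a_e^2}{v_e}.
\]
\item[(ii)] If the couplings outside $E_0$ are deterministic, then every real function $X$ of the spins satisfies
\[
\Var\av X\le\Lambda(m)\,\E\av{X;X}.
\]
\end{enumerate}
\end{theorem}

Smoothing by disorder has been proved in a few other settings. Aizenman and Wehr \cite{AW} showed that disorder removes first-order transitions in dimensions $d\le2$. Giacomin and Toninelli \cite{GT} proved the analogue of $\alpha\le0$ for polymer pinning, where the free energy vanishes identically on one side of the transition. On the Nishimori line of a spin glass, gauge symmetry bounds the specific heat \cite{Nis}. For disordered Ising ferromagnets, critical exponents are known on tree-like graphs \cite{DGH}, and there has been recent progress on the planar model with weak disorder \cite{Mah,OAI}. To our knowledge, no earlier result excludes a power-law divergence of the specific heat in dimension three.

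Our proof plays two facts against each other. Suppose that we tilt the law of the disorder slightly towards weaker couplings. The specific heat is a sum of weights of paths and clusters, and each weight can only grow when couplings away from it are weakened. So a gentle tilt cannot reduce the specific heat by much. On the other hand, for a suitable tilt, the positivity of a Fisher information bounds the tilted specific heat in terms of its value at a much larger magnetic field. We repeat the comparison until the field is so large that the specific heat is negligible.

\subsection{Preliminaries}
We use the following notation.
\begin{enumerate}
\item $G=(V,E)$ is a finite graph without loops; parallel edges are allowed. For $Y\subseteq V$, put $\sigma_Y:=\prod_{x\in Y}\sigma_x$. Fix $U\subseteq V$ and let $M:=\sum_{x\in U}\sigma_x$. For $J\in[0,\infty)^E$ and $h\ge0$, let
\[
Z(J,h):=2^{-|V|}\sum_\sigma\exp\Bigl(\sum_eJ_e\sigma_e+hM\Bigr),\qquad F:=\log Z,
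\]
with Gibbs average $\av\cdot=\av\cdot_{J,h}$. We write $\partial_e:=\partial/\partial J_e$ and
\[
K_{ef}:=\av{\sigma_e;\sigma_f}=\partial_e\partial_fF,\qquad\Gamma_h(J):=h\av M_{J,h}.
\]

\item For $W\subseteq E$, the vector $J^W$ is obtained from $J$ by setting the couplings in $W$ to zero. Put
\[
\Delta_WX(J):=X(J)-X(J^W),\qquad R_W(J,h):=\frac{Z(J^W,h)}{Z(J,h)}.
\]

\item For $a\in[0,\infty)^E$, let $\|a\|^2:=\sum_ea_e^2$ and $\|a\|_*^2:=\sum_{x\in V}(\sum_{e\ni x}a_e)^2$. We say that $U$ \emph{covers} $a$ if it contains both endpoints of every edge with $a_e>0$.

\item On $\{0,1\}^E$, the symbol $\vee$ denotes the coordinatewise maximum, $1_e$ is the indicator of $e$, and $D_eX(\eta):=X(\eta\vee1_e)-X(\eta)$.

\item The constant $C$, including the one in $\Lambda$, may increase from line to line. Thus $\Lambda(n)$ absorbs constants and powers of $\log n$, and $\Lambda(n^k)$ may be replaced by $\Lambda(n)$ for fixed $k$.
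\end{enumerate}

We rely on two classical inequalities. The first is Griffiths' inequality \cite{Gin}: $\av{\sigma_Y}\ge0$ and $\av{\sigma_Y;\sigma_{Y'}}\ge0$ for all $Y,Y'\subseteq V$. It shows that $\av{\sigma_Y}$ is nondecreasing in $J$ and $h$. Differentiating $\log R_W$, we get
\begin{equation}\label{eq:Rmono}
R_W(J,h)\text{ is nonincreasing in }h\text{ and in every }J_e.
\end{equation}
The second is T.\,E.~Harris's inequality \cite{Har60}: two bounded nonincreasing functions of independent variables are nonnegatively correlated. We use it in the following form. Let the variables be indexed by $E$ and take finitely many values. Suppose that $P$ is nonincreasing in the variables outside $W$, and that $\Theta'$ is a nondecreasing function of those variables alone. Averaging $P$ over the variables in $W$ first, we obtain
\begin{equation}\label{eq:harris}
\E[P]\;\E[e^{-\Theta'}]\le\E[Pe^{-\Theta'}].
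\end{equation}

\begin{defn}
A measurable function $P(J,h)\ge0$, defined for $h>0$, is a \emph{witness} with \emph{support} $W\subseteq E$ if
\begin{enumerate}
\item[(W1)] $P$ is nonincreasing in $J_f$ for every $f\notin W$;
\item[(W2)] $P(J,h)/(h^2R_W(J,h))$ is nonincreasing in $h$.
\end{enumerate}
A \emph{witness sum} is a finite sum of witnesses, whose supports may differ.
\end{defn}

A witness keeps these properties when multiplied by a nonnegative function of $(J_e)_{e\in W}$, or by a nonnegative nonincreasing function of $J$.

\subsection{Sketch of Proof}
There are four steps.
\begin{enumerate}
\item \textbf{Witness expansion.} Up to a factor of two, $K_{ef}$ is a witness sum (Proposition~\ref{prop:witness}). By \eqref{eq:harris}, tilting the disorder by $e^{-\Theta}$, with $\Theta$ nondecreasing, costs a witness with support $W$ at most a factor $e^{\Delta_W\Theta}$.

\item \textbf{The cost of deleting a witness.} In a field $h$, witnesses for which $\Delta_W\Gamma_h$ is large have exponentially small total weight. The main point is that this stays true when $\Delta_W\Gamma_h$ is averaged over an \emph{independent} copy of the disorder (Proposition~\ref{prop:cost}).

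\item \textbf{An information inequality.} Under any such tilt, the mean Hessian of $\Theta$ is bounded below (Proposition~\ref{prop:info}). We take for $\Theta$ a small multiple of $F(\cdot,\rho h)-F(\cdot,h)$, with $\rho$ large. Its Hessian compares $K$ at the fields $h$ and $\rho h$.

\item \textbf{Induction over layers.} A tilt destroys independence, so it cannot simply be repeated. We split the disorder into $L$ independent layers. At each step we tilt one layer, by a function that has been averaged over the later layers. Those remain independent, and step 2 controls the averaged tilt. The total loss is about $C^L\rho^3$, and we need $\rho^L$ to be a fixed power of $m$. The choice $L\approx\log\rho\approx\sqrt{\log m}$ gives $\Lambda(m)$.
\end{enumerate}

\begin{remark}
Theorem~\ref{thm:general}(i) is sharp up to the factor $\Lambda(m)$. To see this, take $m\ge2$ parallel edges with Bernoulli$(1/m)$ couplings and $a\equiv1$. Both sums are then of order $m^2$. We do not expect $\Lambda$ to be optimal, but it should not be replaceable by a constant, since the specific heat of the planar model is predicted to diverge like $\log\log N$ \cite{DD}. We prove neither the strict inequality $\alpha<0$ expected on $\Z^3$, nor the positivity of $\alpha$ for the pure model. Theorem~\ref{thm:main} concerns bounded expected degrees, so it complements the dense limit theorem of \cite{BM} and does not contain it.
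\end{remark}

\subsection{AI Declaration}
This paper was written by an AI system (Claude). It has not been refereed.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}

The central case is that of two-valued couplings in a positive field. Its proof uses the three propositions of Section~\ref{sec:ingredients}. Corollary~\ref{cor:lattice} is proved in Appendix~\ref{app:lattice}.

\begin{proposition}\label{prop:main}
Let $\underline J\in[0,\infty)^E$ and $b\in[0,B]^E$, and put $J(\eta)_e:=\underline J_e+b_e\eta_e$, where $\eta$ is uniform on $\{0,1\}^E$. Suppose that $U$ covers $a\in[0,\infty)^E$. Then, for $n\ge3$ and $h\ge1/n$,
\[
\sum_{e\ne f}a_ea_fb_eb_f\,\E K_{ef}(J(\eta),h)\le\Lambda(n)\Bigl(\|a\|^2+\frac{\|a\|_*^2}{n}\Bigr),
\]
with $C$ depending only on $B$.
\end{proposition}

\begin{proof}
We regard functions of $J$ as functions on $\{0,1\}^E$ through the map $J(\cdot)$. Let $c_e(J):=a_eb_e\mathbf 1\{J_e\le\underline J_e\}$, so that $c_e=a_eb_e(1-\eta_e)$ on the cube. Define
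\[
\Phi(J,u):=\sum_{e\ne f}c_e(J)c_f(J)K_{ef}(J,u),\qquad u>0.
\]
By Proposition~\ref{prop:witness}(ii)--(iii), there are witnesses $P_i$, with supports $W_i$, such that
\begin{equation}\label{eq:Phi}
\sum_iP_i\le\Phi\le2\sum_iP_i,\qquad\Phi(J,u)\le\frac{B^2\|a\|_*^2}{u}.
\end{equation}
For $e\ne f$, the difference $D_eD_fF$ vanishes unless $\eta_e=\eta_f=0$. In that case it is the integral of $K_{ef}$ over a rectangle with sides $b_e$ and $b_f$. Lemma~\ref{lem:local}(i) therefore gives, on the cube and at every field,
\begin{equation}\label{eq:discrete}
e^{-4B}c_ec_fK_{ef}\le a_ea_fD_eD_fF\le e^{4B}c_ec_fK_{ef}.
\end{equation}

Choose the parameters
\[
L:=\lceil\sqrt{\log n}\,\rceil,\qquad\rho:=e^{2L},\qquad h_k:=\rho^kh,\qquad
\theta:=\frac1{2\log n},\qquad\varepsilon:=\frac{\theta}{e^3\rho^3}.
\]
Then $h_L\ge n$ and $\varepsilon\le\theta\le1$. Let $\eta^1,\dots,\eta^L\in\{0,1\}^E$ be independent, with i.i.d.\ Bernoulli$(p)$ coordinates, where $p:=1-2^{-1/L}$. Their maximum is uniform on the cube, and $r:=p/(1-p)$ lies in $[(\log2)/L,1]$. Write $\Phi_k:=\Phi(\cdot,h_k)$ and $F_k:=F(\cdot,h_k)$, and set
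\[
\varphi_k:=\max_{\xi\in\{0,1\}^E}\E\,\Phi_k(\xi\vee\eta^{k+1}\vee\dots\vee\eta^L),\qquad0\le k\le L.
\]
We claim that there is $C_1=C_1(B)\ge1$ such that
\begin{equation}\label{eq:recursion}
\varphi_k\le C_1\Bigl(\varphi_{k+1}+\frac{\|a\|^2}{r\varepsilon}+\frac{\|a\|_*^2}{n}\Bigr),\qquad0\le k<L.
\end{equation}

Fix $k$ and $\xi$. While proving the claim, we write $\eta$ for $\eta^{k+1}$ and $\zeta$ for the maximum of the later layers, with $\zeta=0$ if there are none. For a function $X$ of the couplings, put
\[
\overline X(\eta):=\E_\zeta\,X\bigl(J(\xi\vee\eta\vee\zeta)\bigr).
\]
This operation commutes with each $D_e$. By Griffiths' inequality, $0\le\partial_e(F_{k+1}-F_k)\le1$. Hence
\[
\Theta:=\varepsilon\,\overline{F_{k+1}-F_k}
\]
is nondecreasing, and $D_e\Theta\le B$. Let $Q$ be the law of $\eta$ reweighted by $e^{-\Theta}/\E e^{-\Theta}$.

\smallskip\noindent\emph{Passing to the tilted law.}
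All witnesses are now evaluated at the field $h_k$. Define
\[
\Theta_i:=\Theta-\varepsilon\,\overline{\Delta_{W_i}(F_{k+1}-F_k)},
\qquad
X_i:=\exp\bigl(e^{-3}\,\overline{\Delta_{W_i}\Gamma_{h_k}}\bigr).
\]
Thus $\Theta_i$ is the function $\Theta$ computed with the couplings in $W_i$ set to zero. It is nondecreasing and does not depend on the coordinates of $\eta$ in $W_i$. By Proposition~\ref{prop:witness}(iv) and the identity $n^{2\theta}=e$,
\[
1\le e^{\Theta-\Theta_i}\le X_i^\theta=e\,(X_i/n^2)^\theta\le e\,(1+X_i/n^2).
\]
The function $\overline{P_i}$ is nonincreasing in the coordinates outside $W_i$. So \eqref{eq:harris} gives
\begin{equation}\label{eq:tilt}
\E\,\overline{P_i}
\le\frac{\E[\overline{P_i}\,e^{-\Theta_i}]}{\E e^{-\Theta_i}}
\le\E_Q\bigl[\overline{P_i}\,e^{\Theta-\Theta_i}\bigr]
\le e\,\E_Q\overline{P_i}+\frac e{n^2}\,\E_Q\bigl[\overline{P_i}X_i\bigr].
\end{equation}
For each fixed $\eta$, the couplings $J(\xi\vee\eta\vee\zeta)$ are independent under $\E_\zeta$. Proposition~\ref{prop:cost} and \eqref{eq:Phi} then show that, for every $\eta$,
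\[
\sum_i\overline{P_i}X_i\le\frac{e^3B^2\|a\|_*^2}{h_k}\le e^3B^2n\|a\|_*^2.
\]
Summing \eqref{eq:tilt} over $i$ and using \eqref{eq:Phi} again, we obtain
\begin{equation}\label{eq:stepone}
\E\,\overline{\Phi_k}\le2e\,\E_Q\overline{\Phi_k}+\frac{2e^4B^2\|a\|_*^2}{n}.
\end{equation}

\smallskip\noindent\emph{Raising the field.}
Apply Proposition~\ref{prop:info} to $\Theta$. The weights in that proposition satisfy $e^{-2B}\le\lambda_e\lambda_f\le1$. Moreover, for $e\ne f$,
\[
D_eD_f\Theta=\varepsilon\,\overline{D_eD_fF_{k+1}}-\varepsilon\,\overline{D_eD_fF_k}
\]
is a difference of two nonnegative terms. Therefore
\[
e^{-2B}\sum_{e\ne f}a_ea_f\,\E_Q\overline{D_eD_fF_k}
\le\sum_{e\ne f}a_ea_f\,\E_Q\overline{D_eD_fF_{k+1}}+\frac{2\|a\|^2}{r\varepsilon}.
\]
By definition, $\overline{\Phi_{k+1}}(\eta)\le\varphi_{k+1}$ for every $\eta$. Together with \eqref{eq:discrete}, this yields
\begin{equation}\label{eq:steptwo}
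\E_Q\overline{\Phi_k}\le e^{10B}\Bigl(\varphi_{k+1}+\frac{2\|a\|^2}{r\varepsilon}\Bigr).
\end{equation}
Combining \eqref{eq:stepone} and \eqref{eq:steptwo} and maximizing over $\xi$ proves \eqref{eq:recursion}.

\smallskip\noindent\emph{Conclusion.}
Since $h_L\ge n$, the bound \eqref{eq:Phi} gives $\varphi_L\le B^2\|a\|_*^2/n$. Also $1/(r\varepsilon)\le CLe^{6L}\log n$. Iterating \eqref{eq:recursion}, we get
\[
\varphi_0\le C_1^L\varphi_L+LC_1^L\Bigl(\frac{\|a\|^2}{r\varepsilon}+\frac{\|a\|_*^2}n\Bigr)
\le\Lambda(n)\Bigl(\|a\|^2+\frac{\|a\|_*^2}n\Bigr).
\]
For uniform $\eta$ and $e\ne f$, Lemma~\ref{lem:local}(ii) gives $\E[(1-\eta_e)(1-\eta_f)K_{ef}]\ge\frac14e^{-4B}\E K_{ef}$. The proposition follows by taking $\xi=0$ in the definition of $\varphi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(i)]
Since $K_{ef}\ge0$, we may assume that $a\ge0$. We first prove a version with a field. Suppose that $U$ contains the endpoints of the edges of $E_0$, that $n\ge3$ and $h\ge1/n$, and that $\sum_{e\in E_0:\,e\ni x}\P(J_e\ne0)\le n$ for every vertex $x$. We claim that
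\begin{equation}\label{eq:field}
\sum_{e,f\in E_0}a_ea_f\,\E K_{ef}(J,h)\le\Lambda(n)\sum_{e\in E_0}\frac{a_e^2}{v_e}.
\end{equation}

We use a Bernoulli decomposition, in the spirit of \cite{AGKW}. For $e\in E_0$, take two independent copies $J_e',J_e''$ of $J_e$, independently over the edges, and put
\[
\underline J_e:=\min(J_e',J_e''),\qquad b_e:=|J_e'-J_e''|,\qquad\hat a_e:=a_eb_e/v_e.
\]
For $e\notin E_0$, put $\underline J_e:=J_e$ and $b_e=\hat a_e:=0$. If $\eta$ is uniform and independent of these variables, then $J(\eta)$ has the law of $J$. Apply Proposition~\ref{prop:main} to $\hat a$, conditionally on $(\underline J,b)$, and take expectations. Since $\E b_e^2=2v_e$, Lemma~\ref{lem:local}(ii) gives
\[
4e^{-4B}\sum_{e\ne f}a_ea_f\E K_{ef}
\le\sum_{e\ne f}\frac{a_ea_f}{v_ev_f}\,\E[b_e^2b_f^2K_{ef}]
\le\Lambda(n)\Bigl(\E\|\hat a\|^2+\frac{\E\|\hat a\|_*^2}n\Bigr),
\]
where the sums run over $E_0$. Here $\E\|\hat a\|^2=2\sum_ea_e^2/v_e$. By the Cauchy--Schwarz inequality,
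\[
\Bigl(\sum_{e\ni x}\hat a_e\Bigr)^2\le\sum_{e\ni x}\hat a_e^2\bigl(1+\#\{f\ni x:\ f\ne e,\ b_f\ne0\}\bigr).
\]
Independence and the bound $\P(b_f\ne0)\le2\P(J_f\ne0)$ give $\E\|\hat a\|_*^2\le2(1+2n)\E\|\hat a\|^2$. The diagonal terms satisfy $K_{ee}\le1\le B^2/v_e$. This proves \eqref{eq:field}.

To remove the field, let $U$ be the set of endpoints of $E_0$, and take $n=m+2$ and $h=1/n$. Then $|hM|\le2$, so the Gibbs measure at zero field has density at most $e^4$ with respect to the one at field $h$. Since $\av{X;X}=\min_c\av{(X-c)^2}$, we have $\av{X;X}_{J,0}\le e^4\av{X;X}_{J,h}$. Taking $X=\sum_ea_e\sigma_e$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(ii)]
For later use we let the observable depend on the couplings. Let $X=X_0(\sigma)+\sum_{f\in E_0}J_fX_f(\sigma)$, with $|X_f|\le\ell_f$. We show that
\begin{equation}\label{eq:variance}
\Var\av X\le\Lambda(m)\Bigl(\E\av{X;X}+\sum_{f\in E_0}v_f\ell_f^2\Bigr).
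\end{equation}
Put $g(J):=\av X$. Let $J^{f,s}$ be $J$ with $J_f$ replaced by $s\in[0,B]$, and let $g_f(s):=\E g(J^{f,s})$. Choose $s_f\in[0,B]$ maximizing $|g_f'|$, so that $\Var g_f(J_f)\le v_fg_f'(s_f)^2$.

We have $\partial_fg=\av{X;\sigma_f}+\av{X_f}$. Replacing $J_f$ by $s_f$ changes the function $X$ by at most $B\ell_f$. So Lemma~\ref{lem:local}(i) gives
\[
|g_f'(s_f)-\mu_f|\le(1+B)\ell_f,\qquad
\mu_f:=\E\bigl[\gamma_f\av{X;\sigma_f}\bigr],\qquad
\gamma_f:=\frac{Z(J,0)^2}{Z(J^{f,s_f},0)^2}\le e^{2B}.
\]
Let $Y:=\sum_fv_f\mu_f\gamma_f\sigma_f$. Since $K_{ef}\ge0$, part (i) with $a_f=v_f|\mu_f|$ gives $\E\av{Y;Y}\le\Lambda(m)\sum_fv_f\mu_f^2$. On the other hand,
\[
\sum_fv_f\mu_f^2=\E\av{X;Y}\le\bigl(\E\av{X;X}\bigr)^{1/2}\bigl(\E\av{Y;Y}\bigr)^{1/2}.
\]
Thus $\sum_fv_f\mu_f^2\le\Lambda(m)\E\av{X;X}$, and
\begin{equation}\label{eq:first}
\sum_{f\in E_0}\Var\bigl(\E[g\mid J_f]\bigr)\le\Lambda(m)\Bigl(\E\av{X;X}+\sum_{f\in E_0}v_f\ell_f^2\Bigr).
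\end{equation}

Now reveal the couplings in $E_0$ one at a time, in an independent uniformly random order, and consider the martingale of conditional expectations of $g$. When $k$ couplings are still hidden, the next one is uniform among them. Apply \eqref{eq:first} to the hidden couplings, conditionally on what has been revealed. It shows that the next increment has second moment at most $1/k$ times the right side of \eqref{eq:first}. Summing over $k\le m$ costs a factor $1+\log m$ and proves \eqref{eq:variance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the complete graph on $N$ vertices, with $J_e=\beta A_e$ and $U=V$. Let $E_0$ consist of the edges with $\P(A_e\ne0)>0$, and put $a_e:=\E A_e$. Since $a_e^2\le\P(A_e\ne0)\,\E A_e^2$, admissibility gives
\[
\sum_{e\in E_0}\frac{a_e^2}{v_e}\le\frac{B^2DN}{2\kappa}.
\]
By Lemma~\ref{lem:local}(ii), at every field,
\[
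\E\av{H;H}=\sum_{e,f}\E[A_eA_fK_{ef}]\le\frac{DN}2+e^{4B}\sum_{e\ne f}a_ea_f\E K_{ef}.
\]
Part (i) now follows from Theorem~\ref{thm:general}(i), because $m\le N^2$.

For part (ii), let $w:=\beta'-\beta>0$. Since $0\le f_N'\le D/2$, we may assume that $w\le1/(2B)$. Put $h:=w^2$ and $g(t):=N^{-1}\E F(tA,h)$, so that $|g-f_N|\le w^2$. Use the two displays above and \eqref{eq:field}, with $2B$ in place of $B$ and $n=\max(3,D,w^{-2})$. They give $g''\le\Lambda(1/w)$ on $[1/(2B),2B]$. Lemma~\ref{lem:convex} then proves (ii).

For part (iii), apply \eqref{eq:variance} to $X=\beta H=\sum_eJ_e\sigma_e$. Here $\ell_e=1$ and $\sum_ev_e\le B^2DN/2$. By part (i), $\Var(\partial_\beta\log\cZ_N)=\Var\av H\le N\Lambda(N)$ on $[1/B,B]$. Integrate in $\beta$ and use Minkowski's inequality.
\end{proof}

\section{Main ingredients for the proof of Proposition~\ref{prop:main}}\label{sec:ingredients}

The first ingredient is deterministic. Its proof combines classical tools: duplicated spins \cite{Leb}, conditioning on a cluster, and the backbone expansion \cite{Aiz,AF}. Part (iii) is essentially the GHS inequality \cite{GHS}. We give the details because we need the exact form of the weights.

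\begin{proposition}\label{prop:witness}
The following assertions hold for $h>0$.
\begin{enumerate}
\item[(i)] For $z\in V$ and $e\in E$, the function $\av{\sigma_z;\sigma_e}$ is a witness sum in which every support contains $e$.
\item[(ii)] For $e,f\in E$, there is a witness sum $\widetilde K_{ef}$ with $\widetilde K_{ef}\le K_{ef}\le2\widetilde K_{ef}$.
\item[(iii)] If $U$ covers $a\in[0,\infty)^E$, then $\sum_{e,f}a_ea_fK_{ef}\le\|a\|_*^2/h$.
\item[(iv)] For $W\subseteq E$ and $\rho\ge1$, we have $0\le\Delta_W\bigl(F(\cdot,\rho h)-F(\cdot,h)\bigr)\le\rho^3\Delta_W\Gamma_h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma,\sigma'$ be independent samples from the Gibbs measure, with joint average $\dav\cdot$. Put $t:=(\sigma+\sigma')/2$, $q:=(\sigma-\sigma')/2$ and $\tau_x:=\sigma_x\sigma_x'$. For $e=xy$ we have $\sigma_e-\sigma_e'=2(q_xt_y+q_yt_x)$. Hence
\begin{equation}\label{eq:dup}
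\av{\sigma_x;\sigma_u}=2\dav{q_xq_u},\qquad
\av{\sigma_z;\sigma_e}=2\sum_{(x,y)}\dav{q_xq_zt_y},\qquad
K_{ef}=2\sum_{(x,y),(u,v)}\dav{q_xq_ut_yt_v},
\end{equation}
where $(x,y)$ and $(u,v)$ run over the two orientations of $e$ and $f$, respectively.

\smallskip\noindent\emph{The cluster expansion.}
Let $T$ be one of $1$, $t_y$ and $t_yt_v$. For $S\subseteq V$, let $\bar S$ be the set of edges with an endpoint in $S$. We claim that
\begin{equation}\label{eq:cluster}
\dav{q_xq_uT}_{J,h}=\sum_Sk_S(J)\,(\cosh h)^{-2|S\cap U|}\,R_{\bar S}(J,h)^2\,\dav T_{J^{\bar S},h}.
\end{equation}
The sum is over the sets $S$ that contain $x$ and $u$ but no vertex appearing in $T$. The coefficient $k_S\ge0$ is a function of the couplings inside $S$, and it does not depend on $T$ or $h$.

To prove this, write $e^{J_e(\sigma_e+\sigma_e')}=1+\psi_e$, and note that $\psi_e=0$ unless $\tau$ agrees at the endpoints of $e$. Expand $\prod_e(1+\psi_e)$ over subsets of $E$, and group the subsets by the vertex set $S$ of the component of $x$:
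\[
\prod_e(1+\psi_e)=\sum_{S\ni x}\ \sum_{\omega:\,(S,\omega)\text{ connected}}\ \prod_{e\in\omega}\psi_e\prod_{e\notin\bar S}(1+\psi_e).
\]
After multiplication by $q_x$, a term vanishes unless $\sigma'=-\sigma$ on all of $S$. In that case $t=0$ and $q=\sigma$ on $S$. So the field terms in $S$ cancel, and $S$ must avoid the vertices of $T$. If $u\notin S$, the sum over the spins in $S$ vanishes by symmetry. If $u\in S$, this sum, with its normalization, is
\[
k_S(J)=4^{-|S|}\sum_{\omega:\,(S,\omega)\text{ connected}}\ \sum_{\sigma\in\{-1,1\}^S}\sigma_x\sigma_u\prod_{e\in\omega}\bigl(\cosh2J_e-1+\sigma_e\sinh2J_e\bigr)\ge0.
\]
The spins outside $S$ contribute $(\cosh h)^{-2|S\cap U|}Z(J^{\bar S},h)^2\dav T_{J^{\bar S},h}$. Dividing by $Z(J,h)^2$ gives \eqref{eq:cluster}.

\smallskip\noindent\emph{The backbone expansion.}
Let $Y\subseteq V$ with $|Y|\le2$, and let $W\subseteq E$. Suppose that an edge $f\notin W$ has an endpoint in $Y$, and put $W':=W\cup\{f\}$. The identity $e^{J_f\sigma_f}=\cosh J_f+\sigma_f\sinh J_f$ gives
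\[
R_W\av{\sigma_Y}_{J^W,h}=(\cosh J_f)\,R_{W'}\av{\sigma_Y}_{J^{W'},h}+(\sinh J_f)\,R_{W'}\av{\sigma_{Y\triangle f}}_{J^{W'},h},
\]
and $|Y\triangle f|\le2$. If there is no such edge, the vertices of $Y$ are isolated under $J^W$, and $\av{\sigma_Y}_{J^W,h}=(\tanh h)^{|Y|}\mathbf 1\{Y\subseteq U\}$.

Iterating from $W=\bar S$, we find that $k_S(\cosh h)^{-2|S\cap U|}R_{\bar S}^2\av{\sigma_Y}_{J^{\bar S},h}$ is a finite sum of terms
\[
k(J)\,(\tanh h)^j\,(\cosh h)^{-2|S\cap U|}\,R_{\bar S}(J,h)\,R_W(J,h).
\]
Here $W\supseteq\bar S$, $0\le j\le2$, and $k\ge0$ depends only on the couplings in $W$. By \eqref{eq:Rmono}, each such term is a witness with support $W$.

\smallskip\noindent\emph{Proof of the assertions.}
Part (i) follows from \eqref{eq:dup} and \eqref{eq:cluster}, because $\dav{t_y}=\av{\sigma_y}$, and $x\in S$ implies $e\in\bar S$. For part (ii), Griffiths' inequality gives
\[
\av{\sigma_y\sigma_v}\le2\dav{t_yt_v}=\av{\sigma_y\sigma_v}+\av{\sigma_y}\av{\sigma_v}\le2\av{\sigma_y\sigma_v}.
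\]
So we define $\widetilde K_{ef}$ by replacing $2\dav{t_yt_v}_{J^{\bar S},h}$ with $\av{\sigma_y\sigma_v}_{J^{\bar S},h}$ in the expansion of $K_{ef}$.

For part (iii), \eqref{eq:cluster} gives $\dav{q_xq_ut_yt_v}\le\dav{q_xq_u}$, and hence $K_{ef}\le\sum_{x\in e,\,u\in f}\av{\sigma_x;\sigma_u}$. With $T=1$, it also shows that $\av{\sigma_x;\sigma_u}$ is nonincreasing in $h$. So $\av{\sigma_x}$ is concave in $h$, and
\[
\sum_{u\in U}\av{\sigma_x;\sigma_u}=\partial_h\av{\sigma_x}\le1/h.
\]
The numbers $a(x):=\sum_{e\ni x}a_e$ vanish outside $U$. Therefore
\[
\sum_{e,f}a_ea_fK_{ef}\le\sum_{x,u\in U}a(x)a(u)\av{\sigma_x;\sigma_u}\le\sum_{x,u\in U}a(x)^2\av{\sigma_x;\sigma_u}\le\frac{\|a\|_*^2}h.
\]

For part (iv), note that $P/h^2$ is nonincreasing in $h$ for every witness $P$, by (W2) and \eqref{eq:Rmono}. By part (i), the same is true of $\av{M;\sigma_e}/h^2=\partial_e\av M/h^2$. Integrating along the segment from $J^W$ to $J$, we see that $\Delta_W\av M_{\cdot,h}/h^2$ is nonnegative and nonincreasing in $h$. Thus
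\[
0\le\int_h^{\rho h}\Delta_W\av M_{\cdot,s}\dd s\le\rho^3h\,\Delta_W\av M_{\cdot,h},
\]
which is (iv).
\end{proof}

The second ingredient is the main step. In it, a witness and the cost of deleting its support are averaged over the disorder separately.

\begin{proposition}\label{prop:cost}
Let $J$ have independent nonnegative coordinates, each taking finitely many values. Let $\sum_iP_i$ be a witness sum with supports $W_i$. Then, for $h>0$,
\[
\sum_i\E[P_i(J,h)]\,\exp\bigl(e^{-3}\,\E[\Delta_{W_i}\Gamma_h]\bigr)
\le e^3\sup_{J'\in[0,\infty)^E}\int_0^1s\sum_iP_i(J',sh)\dd s.
\]
\end{proposition}

\begin{proof}
Define
\[
\Psi(J):=F(J,h)-\int_0^1F(J,sh)\dd s=\int_0^1sh\,\av M_{J,sh}\dd s,
\]
where the second form comes from integration by parts. This function is nondecreasing in $J$. Put
\[
\E^-X:=\frac{\E[Xe^{-\Psi}]}{\E e^{-\Psi}},
\qquad
\mathcal C(W):=\log\frac{\E e^{-\Psi(J^W)}}{\E e^{-\Psi(J)}}\ge0.
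\]

Let $P$ be a witness with support $W$. The first form of $\Psi$ gives
\[
\Delta_W\Psi(J)=\int_0^1\log\frac{R_W(J,sh)}{R_W(J,h)}\dd s.
\]
By (W2), Jensen's inequality and $\int_0^1\log s\dd s=-1$,
\[
\int_0^1sP(J,sh)\dd s\ge P(J,h)\int_0^1s^3\,\frac{R_W(J,sh)}{R_W(J,h)}\dd s\ge P(J,h)\,e^{-3+\Delta_W\Psi(J)}.
\]
Now apply \eqref{eq:harris} with $\Theta'=\Psi(J^W)$, and divide by $\E e^{-\Psi}$. We obtain
\begin{equation}\label{eq:key}
\E[P(J,h)]\,e^{\mathcal C(W)}\le\E^-\bigl[P(J,h)\,e^{\Delta_W\Psi}\bigr]\le e^3\,\E^-\int_0^1sP(J,sh)\dd s.
\end{equation}
Summing \eqref{eq:key} over the $P_i$ proves the proposition, provided that
\begin{equation}\label{eq:linear}
\E[\Delta_W\Gamma_h]\le e^3\,\mathcal C(W)\qquad\text{for every }W\subseteq E.
\end{equation}

We prove \eqref{eq:linear} by using \eqref{eq:key} a second time. By Proposition~\ref{prop:witness}(i), $J_e\av{M;\sigma_e}$ is a witness sum; the factor $J_e$ is allowed because every support contains $e$. Apply \eqref{eq:key} to each of its terms, drop the factors $e^{\mathcal C}\ge1$, and multiply by $h$. The second form of $\Psi$ then gives
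\begin{equation}\label{eq:derivative}
\E[J_e\,\partial_e\Gamma_h]\le e^3\,\E^-\Bigl[J_e\int_0^1sh\,\av{M;\sigma_e}_{J,sh}\dd s\Bigr]=e^3\,\E^-[J_e\,\partial_e\Psi].
\end{equation}
This holds for every finitely supported product law of the couplings. For $u\in(0,1]$, let $J_{(u)}$ be obtained from $J$ by multiplying the couplings in $W$ by $u$. Apply \eqref{eq:derivative} to the law of $J_{(u)}$, sum over $e\in W$, and divide by $u$:
\[
\frac{\mathrm d}{\mathrm du}\,\E\,\Gamma_h(J_{(u)})\le e^3\,\frac{\mathrm d}{\mathrm du}\Bigl(-\log\E e^{-\Psi(J_{(u)})}\Bigr).
\]
Integration over $u\in(0,1]$ gives \eqref{eq:linear}.
\end{proof}

The last ingredient is a discrete form of the positivity of Fisher information. The same computation gives the variance of the innovations of a Gibbs point process \cite{BMP}.

\begin{proposition}\label{prop:info}
Let $0<r\le1$, let $\Theta$ be nondecreasing on $\{0,1\}^E$, and let $Q(\eta)$ be the probability measure proportional to $r^{\sum_e\eta_e}e^{-\Theta(\eta)}$. Put $\lambda_e:=e^{-D_e\Theta}$. Then, for $a\in[0,\infty)^E$,
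\[
-\sum_{e\ne f}a_ea_f\,\E_Q\bigl[\lambda_e\lambda_f\,D_eD_f\Theta\bigr]\le\frac2r\,\|a\|^2.
\]
\end{proposition}

\begin{proof}
Let $I_e:=\eta_e-r(1-\eta_e)\lambda_e$. If $\eta_e=0$, then $Q(\eta\vee1_e)=r\lambda_e(\eta)Q(\eta)$. Hence every function $X$ satisfies
\[
\E_Q[I_eX]=r\,\E_Q\bigl[(1-\eta_e)\lambda_eD_eX\bigr].
\]
Since $\lambda_e\le1$ and $D_eI_e=(1-\eta_e)(1+r\lambda_e)\le2$, we get $\E_QI_e^2\le2r$. For $f\ne e$,
\[
D_eI_f=r(1-\eta_f)\lambda_f\bigl(1-e^{-D_eD_f\Theta}\bigr)\le r(1-\eta_f)\lambda_f\,D_eD_f\Theta.
\]
Because $D_eD_f\Theta$ vanishes unless $\eta_e=\eta_f=0$, it follows that $\E_Q[I_eI_f]\le r^2\,\E_Q[\lambda_e\lambda_fD_eD_f\Theta]$. Insert both bounds into $\E_Q(\sum_ea_eI_e)^2\ge0$ and divide by $r^2$.
\end{proof}

\appendix

\section{Some elementary estimates}

\begin{lemma}\label{lem:local}
Let $e\ne f$ be edges and let $h\ge0$.
\begin{enumerate}
\item[(i)] For every function $X$ of the spins, $Z^2\av{X;\sigma_f}$ does not depend on $J_f$. If $J_e$ and $J_f$ are each changed by at most $B$, then $K_{ef}$ changes by a factor in $[e^{-4B},e^{4B}]$.
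\item[(ii)] Suppose that $J_e$ and $J_f$ each take values in an interval of length $B$. Let $\phi\ge0$ be a random variable such that $(\phi,J_e,J_f)$ is independent of the other couplings. Then
\[
e^{-4B}\,\E\phi\;\E K_{ef}\le\E[\phi K_{ef}]\le e^{4B}\,\E\phi\;\E K_{ef}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2\av{X;\sigma_f}=\dav{(X(\sigma)-X(\sigma'))(\sigma_f-\sigma_f')}$. Only pairs with $\sigma_f+\sigma_f'=0$ contribute, and their unnormalized weights do not involve $J_f$. In particular, $Z^2K_{ef}$ depends on neither $J_e$ nor $J_f$. Since $|\partial_eF|,|\partial_fF|\le1$, part (i) follows.

For (ii), let $K'$ be $K_{ef}$ with $(J_e,J_f)$ replaced by an independent copy. Then $K'$ has the law of $K_{ef}$, is independent of $\phi$, and is within a factor $e^{4B}$ of $K_{ef}$.
\end{proof}

\begin{lemma}\label{lem:convex}
On $[\beta-w,\beta+2w]$, let $f$ be convex and let $g$ be twice continuously differentiable, with $|f-g|\le w^2$ and $g''\le K$. Then the one-sided derivatives of $f$ satisfy
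\[
f_+'(\beta+w)-f_-'(\beta)\le(2K+4)w.
\]
\end{lemma}

\begin{proof}
By convexity, $w$ times the left side is at most $f(\beta+2w)-f(\beta+w)-f(\beta)+f(\beta-w)$. Replacing $f$ by $g$ changes this by at most $4w^2$. For $g$, it equals $\int_0^w[g'(\beta+w+s)-g'(\beta-w+s)]\dd s\le2Kw^2$.
\end{proof}

\section{Lattice models}\label{app:lattice}

In the site-diluted model the couplings are dependent, so Theorem~\ref{thm:general} does not apply directly. However, a site with exactly two occupied neighbors acts like a single random bond. We show that such sites carry a fixed fraction of the specific heat. The argument is a local modification in the style of \cite{AG}, made in a random-cluster representation of two replicas; see \cite{PV} for representations of this kind.

\begin{lemma}\label{lem:site}
In the site-diluted model, $f_N''(\beta)\le\Lambda(N)$ for $\beta\in[1/B,B]$, with $C=C(d,p,B)$.
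\end{lemma}

\begin{proof}
Let $G$ be the cube with its nearest-neighbor edges, let $h=0$, and put $J_{xy}:=\beta\upsilon_x\upsilon_y$. Call $x$ \emph{occupied} if $\upsilon_x=1$. With $\tau=\sigma\sigma'$ as in Section~\ref{sec:ingredients},
\[
e^{J_e(\sigma_e+\sigma_e')}=e^{-J_e(1+\tau_e)}+2\sinh(2J_e)\,\mathbf 1\{\tau_e=\sigma_e=1\}.
\]
Expand the product over edges, and let $\omega\subseteq E$ be the set where the second term is chosen. Summing over $\sigma$ gives the probability measure
\begin{equation}\label{eq:pi}
\pi(\upsilon,\tau,\omega):=\frac{\P(\upsilon)\,2^{k(\omega)}}{4^NZ(J,0)^2}\prod_{e\in\omega}2\sinh(2J_e)\mathbf 1\{\tau_e=1\}\prod_{e\notin\omega}e^{-J_e(1+\tau_e)},
\end{equation}
where $k(\omega)$ is the number of components of $(V,\omega)$. Given $(\upsilon,\tau,\omega)$, the configuration $\sigma$ has independent uniform signs on these components.

Let $(x,y)$ and $(u,v)$ be oriented edges. Let $\cE_{xy,uv}$ be the event that $\tau_x=-1$, $\tau_y=1$, and $\omega$ connects $x$ to $u$ and $y$ to $v$. Since $\tau$ is constant on components,
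\begin{equation}\label{eq:event}
\dav{q_xq_ut_yt_v}=\pi(\cE_{xy,uv}\mid\upsilon).
\end{equation}
Let $\chi_{xy}$ be the indicator that $x$ and $y$ are occupied and $x$ has exactly two occupied neighbors.

Suppose that $x$ and $u$ are at distance at least three, and let $V_x$ and $V_u$ be their sets of neighbors. Take a configuration of positive probability in $\cE_{xy,uv}$. In the component of $x$, choose a shortest path from $V_x$ to $V_u$, with endpoints $x'$ and $u'$. Do the same in the component of $y$, with endpoints $y'$ and $v'$. The two paths are disjoint, consist of occupied sites, and meet $V_x\cup V_u$ only at their endpoints.

Now vacate all sites of $V_x\cup V_u$ other than $x',y',u',v'$, and remove their edges from $\omega$. Then add $xx'$ and $uu'$ to $\omega$. The new configuration has positive probability, lies in $\cE_{xy',uv'}$, and has $\chi_{xy'}=\chi_{uv'}=1$. Only boundedly many sites and edges have changed, all near $x$ or $u$. So the map has boundedly many preimages, and by \eqref{eq:pi} it changes the probability by a bounded factor. With \eqref{eq:event} and \eqref{eq:dup}, this gives
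\[
\E\dav{q_xq_ut_yt_v}\le C\sum_{y'\in V_x}\sum_{v'\in V_u}\E\bigl[\chi_{xy'}\chi_{uv'}K_{xy',uv'}\bigr].
\]
There are $O(N)$ pairs of oriented edges with $x$ and $u$ at distance less than three. Summing over all pairs, we obtain
\[
\E\av{H;H}\le\sum_{e,f}\E K_{ef}\le CN+C\,\E\av{Y;Y},\qquad Y:=\sum_{(x,y)}\chi_{xy}\sigma_x\sigma_y.
\]

Split $Y$ into $4d$ sums, according to the parity of $x$ and the direction $y-x$. By the Cauchy--Schwarz inequality it suffices to treat one of them, say $Y'$, with direction $\mathbf e$. Call a site $x$ of the given parity \emph{active} if it has exactly two occupied neighbors and one of them is $x+\mathbf e$. This depends only on the sites of the other parity. Condition on those sites, and also on the inactive sites of the given parity. The variables $\upsilon_x$ at active sites remain i.i.d., and
\[
Y'=\sum_{x\text{ active}}\upsilon_x\sigma_x\sigma_{x+\mathbf e}.
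\]

For each active $x$, replace the coupling $\beta\upsilon_x$ to its other occupied neighbor by $\beta$. A vacant active site then becomes a leaf. At zero field this does not change the joint law of the occupied spins, so it does not change $\av{Y';Y'}$. In the new model the only random couplings are $J_{x,x+\mathbf e}=\beta\upsilon_x$ for active $x$, and they are independent. Since $K_{ef}\ge0$, the thermal variance of $Y'$ is at most that of $\sum_{x\text{ active}}\sigma_x\sigma_{x+\mathbf e}$. Theorem~\ref{thm:general}(i) now gives
\[
\E\av{Y';Y'}\le\frac{N\Lambda(N)}{\beta^2p(1-p)},
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
The random-bond model is admissible, with $D=2d$ and $\kappa=\Var A_e/\E A_e^2>0$. So the bound $f_N''\le\Lambda(N)$ holds on compact subsets of $(0,\infty)$ for both models, by Theorem~\ref{thm:main}(i) and Lemma~\ref{lem:site}.

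Cut a large cube into translates of a cube with $N$ sites. Since $|\partial_eF|\le1$, deleting the edges between the translates shows that $f$ exists and that $|f-f_N|\le d\beta N^{-1/d}$. The function $f$ is convex. Given $\beta\in[1/B,B]$ and $0<w\le1/(2B)$, choose $N$ of order $w^{-2d}$ such that $|f-f_N|\le w^2$ on $[1/(2B),2B]$. Lemma~\ref{lem:convex}, with $g=f_N$, gives
\[
f_+'(\beta+w)-f_-'(\beta)\le w\,\Lambda(1/w).
\]
Letting $w\to0$ shows that $f$ is differentiable. The display then gives the stated modulus of continuity for small $w$, and for larger $w$ it follows from $0\le f'\le d$.

Finally, suppose that $f''\ge c|\beta-\beta_c|^{-\alpha}$ almost everywhere on one side of $\beta_c$, with $\alpha>0$. Since $f'$ is nondecreasing, it then changes by at least $cw^{1-\alpha}$ over the adjacent interval of length $w$, for all small $w$. This contradicts the bound $w\Lambda(1/w)$.
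\end{proof}

\end{document}
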